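\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=magenta]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}

\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cI{\mathcal{I}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\CC{\mathbf{C}}
\def\PP{\mathbf{P}}
\def\QQ{\mathbf{Q}}
\def\Aff{\mathrm{Aff}}
\def\Ext{\mathrm{Ext}}
\def\Hom{\mathrm{Hom}}
\def\IC{\mathrm{IC}}
\def\dgPer{\mathrm{dgPer}}
\newcommand{\git}{/\!\!/}
\newcommand{\qtimes}[1]{\times^{#1}}

\title[Spherical varieties and the Soergel--Lunts conjecture]{Purity on spherical varieties and a counterexample to the Soergel--Lunts conjecture}
\author{Claude}
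\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\renewcommand{\thesubsection}{\arabic{subsection}}

\subsection{Introduction}
Let $G$ be a connected complex reductive group and $B$ a Borel subgroup. In the work of Adams-Barbasch-Vogan \cite{ABV}, representations of real groups are parametrized by simple $B$-equivariant perverse sheaves on symmetric varieties. Soergel \cite{So} proposed that the whole equivariant derived category can be recovered from the graded algebra $\cE$ of extensions between these sheaves. The main theorem of Virk's note \cite{V1} says that the Hodge structure on these $\Ext$ groups is Tate and pure. Soergel-Virk-Wendt \cite{SVW} went on to prove Soergel's formality statement. They treat parabolic orbits on symmetric varieties and on flag varieties, as well as Borel orbits on the wonderful compactification of an adjoint group.

The general expectation is the \emph{Soergel--Lunts conjecture} (\cite[0.1.3]{Lun}; see also \cite[\S1]{Sch}): if a reductive group acts on a projective variety with finitely many orbits, then the equivariant derived category is equivalent to the perfect derived category of $\cE$, regarded as a dg-algebra with zero differential. Further known cases include toric varieties \cite{Lun}, smooth complete symmetric varieties \cite{Gu} and toroidal group embeddings \cite{J}. The case of Borel orbits on flag varieties was first settled in \cite{Sch}.

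This note contains three results.
\begin{enumerate}
\item Virk's theorem holds for \emph{every} spherical variety, homogeneous or not, and for the orbits of every parabolic subgroup (Theorem \ref{main}). Parity vanishing and formality follow (Corollaries \ref{parity} and \ref{formalcases}).
\item Purity and formality hold for all actions of $G$ with finitely many orbits and complexity at most one (Theorem \ref{cone}, Corollary \ref{formalcases}).
\item The Soergel--Lunts conjecture is false. It fails for a smooth projective ninefold with an action of $SL_2\times SL_2\times PGL_2$, and for an invariant divisor in it of complexity two (Theorem \ref{counter}). So the bound in (2) is optimal. In these examples the two triangulated categories are not even abstractly equivalent.
\end{enumerate}

The arguments of \cite{MS} and \cite{V1} ascend from clean local systems, and they require a contracting slice to each orbit. The proof of (1) needs neither. It descends from the open orbit, treating all pure complexes at once (Proposition \ref{descend}).\footnote{Induction along minimal parabolics is a standard tool for Borel orbits, see \cite{RS}, \cite{Br}. The point here is that one step of it gives a lower bound on weights which matches the upper bound coming from purity.}
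The example in (3) is built around the hypersurface $x_1x_2y_1y_2=(x_1-x_2)^3(y_1-y_2)^3$, whose local intersection cohomology has a class of degree $1$ and weight $0$.

\subsection{Conventions}\label{s:conventions}
Varieties are over $\CC$ and algebraic groups are linear. Sheaves are taken in the analytic topology, with coefficients in $\QQ$. Statements not involving Hodge structures carry over to any field of characteristic zero by extension of scalars. Functors are derived.

If $\Gamma$ acts on $X$, then $\Gamma_x$ is the isotropy group of $x$ and $\Gamma_x^0$ is its identity component. We write $[X/\Gamma]$ for the quotient stack and $D_\Gamma(X)$ for the bounded constructible equivariant derived category \cite{BL}. Its counterpart for mixed Hodge modules is $DM_\Gamma(X)$, see \cite{Sa}, \cite{T}. A mixed object and its underlying complex are denoted by the same symbol. Recall that $f^*,f_!$ preserve upper bounds on weights, and $f_*,f^!$ preserve lower bounds. A graded Hodge structure $H^\bullet$ is \emph{pure of weight $w$} if each $H^k$ is pure of weight $w+k$. The phrase `weights $\geq w$' is understood likewise. The equivariant cohomology ring of a point is $H^*_\Gamma$.

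The letter $G$ always denotes a connected reductive group, with Borel subgroup $B$. The \emph{complexity} of an irreducible $G$-variety is the codimension of a general $B$-orbit. By a theorem of Vinberg \cite{Vi}, it also bounds the codimension of a general $B$-orbit in any irreducible $B$-stable subvariety. A $G$-variety is \emph{spherical} if it has finitely many $B$-orbits. Normality is not assumed.

\subsection{Orbits and slices}\label{s:slices}
For a simple reflection $s$, let $P_s\supseteq B$ be the corresponding minimal parabolic.

\begin{lemma}\label{raise}
If a $B$-orbit $v$ is not open in $G\cdot v$, then $\dim(P_s\cdot v)>\dim(v)$ for some $s$.
\end{lemma}
\begin{proof}
Otherwise $\overline v$ is stable under every $P_s$, hence under $G$.
\end{proof}

The next statement is a variant of the local structure theorem combined with Luna's construction of slices \cite{Lu}.

\begin{lemma}\label{slice}
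Let $X$ be a normal irreducible $G$-variety, $Y$ a $G$-orbit, and $Y^\circ\subseteq Y$ a non-empty $B$-stable open subset. There exist a parabolic $Q\supseteq B$, a point $y$ with $Q\cdot y\subseteq Y^\circ$ and $K=Q_y^0$ reductive, and a normal irreducible affine $K$-stable subvariety $S\subseteq X$ through $y$, such that $Q\qtimes{K}S\to X$ is \'etale.
\end{lemma}
\begin{proof}
By Sumihiro's theorem \cite{Su} we may shrink $X$ around $Y$ and embed it equivariantly in the projective space of a $G$-module. Let $I$ be the ideal of $\overline X-X$ in the homogeneous coordinate ring of $\overline X$. Its image in the coordinate ring of $\overline Y$ is non-zero. So this image contains a homogeneous $B$-eigenvector of positive degree vanishing on $\overline Y-Y^\circ$. Using complete reducibility, lift it to a homogeneous $B$-eigenvector $f\in I$. The affine variety $X_f=\{f\neq0\}\subseteq\overline X$ lies in $X$, and $\emptyset\neq X_f\cap\overline Y\subseteq Y^\circ$.

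Let $Q$ be the stabilizer of the line $\CC f$. Then $G\qtimes{Q}X_f$ is the locus in $\overline X\times G/Q$ where the section $(x,gQ)\mapsto (gf)(x)$ of an ample line bundle does not vanish. Hence it is affine. Its closed subset $G\qtimes{Q}(X_f\cap \overline Y)$ contains a closed orbit, say that of $[1,y]$. This orbit is affine, so $Q_y$ is reductive by Matsushima's criterion.

Embed $X_f$ as a closed $Q$-stable subvariety of a $Q$-module $V$. Let $N\subseteq V$ be a $K$-stable complement to the tangent space of $Q\cdot y$ at $y$. The points $n\in y+N$ such that $Q\qtimes{K}(y+N)\to V$ is not \'etale at $[1,n]$ form a closed $K$-stable set avoiding $y$. Choose a $K$-invariant function $h$ on $y+N$ vanishing on this set but not at $y$. Let $S$ be the scheme theoretic intersection $X_f\cap\{h\neq 0\}$. By base change, $Q\qtimes{K}S\to X_f$ is \'etale. In particular, $S$ is normal. Replace it by its component through $y$.
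\end{proof}

The following is known (see \cite{N} for the method, and \cite{Ki} for related statements on good moduli spaces). A proof is included for convenience.

\begin{lemma}\label{retract}
Let a reductive group $K$ act on an affine variety $S$ with a fixed point $y$. Let $q\colon S\to S\git K$ be the quotient. Then $(q_*\cF)_{q(y)}\to\cF_y$ is an isomorphism for all $\cF\in D_K(S)$.
\end{lemma}
\begin{proof}
We may assume that $S$ is a $K$-module and $y=0$. Fix a Hermitian norm invariant under a maximal compact subgroup, with moment map $\mu$. Let $\phi_t$, $t\geq0$, be the downward gradient flow of $|\mu|^2$. The gradient at $v$ is the infinitesimal action of an element of $\mathrm{Lie}(K)$ depending smoothly on $v$. So $\phi_t(v)=k(t,v)v$, with $k(t,v)\in K$ continuous and $k(0,v)=1$. The derivative of $|\phi_t(v)|^2$ is a negative constant times $|\mu(\phi_t(v))|^2$. Thus $|\phi_t(v)|$ decreases to a limit $n(v)$, and the trajectory has an accumulation point in $\mu^{-1}(0)$.

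The closed cone $\mu^{-1}(0)$ meets $q^{-1}(q(0))$ only in $0$ \cite{KN}. Hence $n$ is bounded above and below by positive multiples of $\max|f_i|^{1/\deg f_i}$, where the $f_i$ are homogeneous generators of the invariants. So the sets $\{n<\epsilon\}$ are cofinal with the preimages of neighbourhoods of $q(0)$.

Now $\{n<\epsilon\}$ is the increasing union of the open sets $U_t=\{v : |\phi_t(v)|<\epsilon\}$. The flow preserves each $U_t$, and exhibits $\phi_t\colon U_t\to U_0$ as a homotopy inverse of the inclusion. Via $k$, equivariance identifies the pullback of $\cF$ along this homotopy with its pullback along the projection. So $H^*(U_t;\cF)\to H^*(U_0;\cF)$ is bijective. Let $t\to\infty$ and then $\epsilon\to0$, noting that $U_0$ is the ball of radius $\epsilon$.
\end{proof}

\begin{prop}\label{acyclic}
Let $X$ be normal, irreducible and spherical. Let $v$ be a $B$-orbit that is open in $G\cdot v$. There are a point $y\in v$, a closed subgroup $K'\subseteq B$, and a $K'$-stable subvariety $S\ni y$ with finitely many $K'$-orbits, such that $S\to[X/B]$ is smooth and restriction
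\[ H^*(S;\cA)\to H^*(\cA_y) \]
is an isomorphism for all $\cA\in D_B(X)$.
\end{prop}
\begin{proof}
Apply Lemma \ref{slice} with $Y^\circ=v$, and put $K'=K\cap B$. As $Q\cdot y=B\cdot y$, the group $Q_y$ is transitive on the connected variety $Q/B$. Hence so is $K$. Thus $K'$ is parabolic in $K$, and in particular connected. Moreover, $B\qtimes{K'}S=Q\qtimes{K}S$ is \'etale over $X$. So $S\to[X/B]$ is smooth, $K'$ has finitely many orbits on $S$, and $S\git K$ is a point.

Apply Lemma \ref{retract} to the direct image of $\cA|_S$ under the proper map $[S/K']\to[S/K]$, and take $K$-equivariant cohomology. By proper base change, we find that $H^*_{K'}(S;\cA)\to H^*_{K'}(\cA_y)$ is bijective. So the cone of $R\Gamma(S;\cA)\to\cA_y$ is an object of $D_{K'}(\mathrm{pt})$ without equivariant cohomology. It is zero, since its lowest non-zero cohomology group would survive in equivariant cohomology.
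\end{proof}

\subsection{Mixed structures}\label{s:mixed}
A mixed Hodge structure is \emph{Tate} if all its Hodge types are of the form $(n,n)$. Call $\cA\in DM_\Gamma(X)$ \emph{$\ast$-Tate}, resp.\ \emph{$\ast$-pure of weight $w$}, if the cohomology of each stalk is Tate, resp.\ pure of weight $w$. Define \emph{$!$-Tate} and \emph{$!$-pure} using costalks. We say \emph{pointwise} Tate, or pure, if both conditions hold.

Two standard facts about a single orbit $\Gamma/\Gamma_x$ will be used repeatedly.
\begin{enumerate}
\item[(a)] The cohomology sheaves of an object of $DM_\Gamma(\Gamma/\Gamma_x)$ are variations of mixed Hodge structure that become constant on the finite cover $\Gamma/\Gamma_x^0$. So each is a summand of the direct image of a constant variation on that cover.
\item[(b)] For each linear algebraic group $L$, the ring $H^*_L$ is Tate and pure of weight $0$, and $H^*(L)$ is Tate \cite[\S9.1]{D}. Consequently $H^*(\Gamma/\Gamma_x^0)$ is Tate.
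\end{enumerate}
The next lemma is the d\'evissage used in \cite{V1} and \cite{V2}.

\begin{lemma}\label{devissage}
Let $\Gamma$ act on $X$ with finitely many orbits, and let $\cA,\cB\in DM_\Gamma(X)$.
\begin{enumerate}
\item If $\cA$ is $\ast$-Tate, then $H^*_c(X;\cA)$ is Tate. If $\cB$ is $!$-Tate, then $H^*(X;\cB)$ is Tate. If both hold, then $\Ext^\bullet_\Gamma(\cA,\cB)$ is Tate.
\item If $\cA$ is $\ast$-pure of weight $a$ and $\cB$ is $!$-pure of weight $b$, then $\Ext^\bullet_\Gamma(\cA,\cB)$ is pure of weight $b-a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Filtering by orbits, we may replace $\cA,\cB$ by $j^*\cA,j^!\cB$, where $j$ is the inclusion of an orbit $\Gamma/\Gamma_x$. The statements on cohomology then follow from (a) and (b). So do those on $\Ext$, which is the abutment of a spectral sequence starting from the $\Gamma_x/\Gamma_x^0$-invariants in $H^*_{\Gamma^0_x}\otimes\Hom(H^*(\cA_x),H^*(\cB_x))$.
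\end{proof}

Let $X$ be spherical and $s$ a simple reflection. Consider the $\PP^1$-fibration $\pi\colon[X/B]\to[X/P_s]$. For $\cA\in DM_B(X)$ and $x\in X$, let $\cA^x$ be the pullback of $\cA$ along
\[ \PP^1=B\backslash P_s\to[X/B],\qquad Bp\mapsto px. \]
It is equivariant for $(P_s)_x$, whose orbits on $\PP^1$ correspond to the $B$-orbits in $P_s\cdot x$. Proper base change gives
\begin{equation}\label{stalk}\tag{$\ast$}
H^*((\pi^*\pi_*\cA)_{x'})\simeq H^*(\PP^1;\cA^x)\quad\mbox{for every }x'\in P_s\cdot x.
\end{equation}

\begin{lemma}\label{pistable}
The functor $\pi^*\pi_*$ preserves pure objects of weight $w$, and it preserves $!$-Tate objects.
\end{lemma}
\begin{proof}
As $\pi$ is smooth and projective, $\pi^*\pi_*$ preserves purity and commutes with Verdier duality up to shift and twist. It preserves $\ast$-Tate objects by \eqref{stalk} and Lemma \ref{devissage}. Now dualize.
\end{proof}

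\begin{prop}\label{descend}
Let $X$ be normal, irreducible and spherical, and let $\cA\in DM_B(X)$.
\begin{enumerate}
\item If $\cA$ is pure of weight $w$, then it is pointwise pure of weight $w$.
\item $\cA$ is $!$-Tate if and only if it is $\ast$-Tate.
\end{enumerate}
\end{prop}
\begin{proof}
By duality, it suffices to prove the following for each $B$-orbit $v$: \emph{every} pure object of weight $w$ has pure stalks of weight $w$ on $v$, and \emph{every} $!$-Tate object has Tate stalks on $v$. The stalks of a pure object have weights $\leq w$, so only the lower bound is at issue. We use descending induction on $\dim(v)$.

Suppose $v$ is open in $G\cdot v$, and take $S\ni y$ as in Proposition \ref{acyclic}. Restriction to $S$ is a smooth pullback. If $\cA$ is pure of weight $w$, then so is $\cA|_S$, and $H^*(\cA_y)=H^*(S;\cA)$ has weights $\geq w$. If $\cA$ is $!$-Tate, then so is $\cA|_S$, and $H^*(S;\cA)$ is Tate by Lemma \ref{devissage}.

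Otherwise, choose $s$ as in Lemma \ref{raise}, and let $v'$ be the open $B$-orbit in $P_s\cdot v$. Fix $x\in v$, and let $C\subseteq\PP^1$ be the open $(P_s)_x$-orbit corresponding to $v'$. Its complement $\Phi$ is finite and contains the base point, where the stalk of $\cA^x$ is $\cA_x$. There is an exact sequence
\[ H^k(\PP^1;\cA^x)\longrightarrow\bigoplus_{z\in\Phi}H^k(\cA^x_z)\longrightarrow H^{k+1}_c(C;\cA^x). \]

Assume $\cA$ is pure of weight $w$. By \eqref{stalk}, the left term is a stalk cohomology group of $\pi^*\pi_*\cA$ at a point of $v'$. By Lemma \ref{pistable} and induction, it is pure of weight $w+k$. Again by induction, each $\mathcal H^j(\cA^x)|_C$ has stalks that are pure of weight $w+j$. Since $C$ is an affine curve, only
\[ H^1_c(C;\mathcal H^k(\cA^x))\quad\mbox{and}\quad H^2_c(C;\mathcal H^{k-1}(\cA^x)) \]
contribute to the right term. For a smooth curve, the group $H^1_c$ has non-negative weights and $H^2_c$ has weight $2$. So, by (a), all weights occurring in these two groups are at least $w+k$. Hence the same is true of the middle term, as required.

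Assume instead that $\cA$ is $!$-Tate. The left term is Tate by \eqref{stalk}, Lemma \ref{pistable} and induction. The right term is Tate by induction and Lemma \ref{devissage}. So the middle term is Tate.
\end{proof}

Suppose $\Gamma$ acts on $X$ with finitely many orbits. An irreducible equivariant local system $V_\tau$ on an orbit has finite monodromy, and we regard it as a variation of Hodge structure of type $(0,0)$. Let $d_\tau$ be the dimension of the orbit and $j$ its inclusion. Then $\cL_\tau=j_{!*}V_\tau[d_\tau]$ is pure of weight $d_\tau$. The $\cL_\tau$ are the simple equivariant perverse sheaves. Up to twist, they are permuted by Verdier duality.

\begin{thm}\label{main}
Let $X$ be a spherical $G$-variety and $P\supseteq B$ a parabolic subgroup. Every simple $P$-equivariant perverse sheaf $\cL_\tau$ on $X$ is pointwise pure and pointwise Tate. Moreover, $\Ext^\bullet_P(\cL_\tau,\cL_\gamma)$ is Tate and pure of weight $d_\gamma-d_\tau$.
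\end{thm}
\begin{proof}
By Lemma \ref{devissage}, only the first assertion needs proof. As $\cL_\tau$ is the intermediate extension of its restriction to the open $B$-orbit in its support, we may assume $P=B$. Let $Y$ be the $G$-orbit containing that $B$-orbit. The normalization of $\overline Y$ is finite over $X$ and an isomorphism over $Y$. Direct image along it preserves intermediate extensions and both pointwise conditions. So we may assume that $X$ is normal and irreducible.

Pointwise purity is now Proposition \ref{descend}(1). Let $j$ be the inclusion of a locally closed $B$-stable subset. Evidently $j_!j^*$ preserves $\ast$-Tate objects and $j_*j^!$ preserves $!$-Tate objects. By Proposition \ref{descend}(2), both functors preserve pointwise Tate objects. The same therefore holds for $j_*j^*=(j_*j^!)(j_!j^*)$. Truncation on a single orbit also preserves the Tate condition. Deligne's construction produces $\cL_\tau$ from the extension by zero of $V_\tau$ by these operations, shifts and cones.
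\end{proof}

\begin{cor}\label{parity}
In this situation, $\mathcal H^k(\cL_\tau)=0$ unless $k\equiv d_\tau \pmod 2$, and $\Ext^k_P(\cL_\tau,\cL_\gamma)=0$ unless $k\equiv d_\tau+d_\gamma\pmod 2$.
\end{cor}
\begin{proof}
A Tate structure has only even weights.
\end{proof}

For $G$-orbits, purity persists one step beyond the spherical case.

\begin{thm}\label{cone}
Let $G$ act on $X$ with finitely many orbits, each of complexity at most $1$. Every simple $G$-equivariant perverse sheaf $\cL_\tau$ is pointwise pure, and $\Ext^\bullet_G(\cL_\tau,\cL_\gamma)$ is pure of weight $d_\gamma-d_\tau$.
\end{thm}
\begin{proof}
As before, we may assume that $X$ is normal and irreducible. By duality and Lemma \ref{devissage}, it suffices to show that the stalks of $\cL_\tau$ on each orbit $Y$ have weights $\geq d_\tau$. The object $\cL_\tau$ is a successive extension of the $j_*j^!\cL_\tau$, with $j$ running through the inclusions of orbits, and $j^!\cL_\tau$ has weights $\geq d_\tau$. By (a), it is enough to prove that for each map $\tilde\jmath\colon G/G_x^0\to X$, the stalks of $\tilde\jmath_*\QQ$ on $Y$ have weights $\geq0$.

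Apply Lemma \ref{slice} with $Y^\circ=Y$. By Vinberg's theorem, general $Q$-orbits have codimension at most $1$ in each irreducible $Q$-stable subvariety of $X$. The same then holds for $K$-orbits in $S$, and in $S'=S\times_XG/G_x^0$. In particular, the normal variety $C=S\git K$ is a point or a smooth curve. Let $o\in C$ be the image of $y$, and $h\colon S'\to C$ the evident map. Since $S\to[X/G]$ is smooth, $S'$ is smooth. Smooth base change and Lemma \ref{retract} give
\[ (\tilde\jmath_*\QQ)_y\simeq(h_*\QQ)_o. \]
The complex $h_*\QQ$ has weights $\geq0$. So we are done if $C$ is a point.

Let $C$ be a curve. By Rosenlicht's theorem, $S'$ is a finite union of $K$-stable pieces with geometric quotients, each of dimension at most $1$. So a general fibre of $h$ is smooth and has finitely many $K$-orbits. By Lemma \ref{devissage} its cohomology is Tate. Hence, on a punctured Zariski neighbourhood $g\colon C^\circ\hookrightarrow C$ of $o$, each weight graded piece $M$ of $R^kh_*\QQ$ is a polarizable variation of some type $(n,n)$, with $2n\geq k$. Its monodromy at $o$ is unitary and quasi-unipotent, hence finite. Thus $(g_*M)_o$ has weight $2n$ in degree $0$ and weight $2n+2$ in degree $1$. It follows that $(g_*g^*h_*\QQ)_o$ has weights $\geq0$. The costalk of $h_*\QQ$ at $o$ has weights $\geq 0$ as well, and $(h_*\QQ)_o$ is an extension of these two complexes.
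\end{proof}

We add three comments.
\begin{enumerate}
\item For $X=G/H$ one has $D_P(X)=D_{P\times H}(G)=D_H(G/P)$. The main theorem of \cite{V1} is the case of Theorem \ref{main} in which $P=B$ and $H$ is symmetric.
\item Vanishing of odd local intersection cohomology for $G$-orbit closures in spherical varieties is due to Brion-Joshua \cite{BJ}. For Borel orbits, the cases of symmetric varieties and wonderful group compactifications are treated in \cite{LV}, \cite{MS} and \cite{Sp}.
\item Any sequence of functors $\pi^*\pi_*$ takes $\cL_\tau$ to a pure, pointwise Tate object. Such an object is a direct sum of shifts and Tate twists of the $\cL_\gamma$. So the positivity statement for Hecke modules in \cite{V1} extends to all spherical varieties.
\end{enumerate}

\subsection{Formality}\label{s:formality}
Let $\Gamma$ act on $X$ with finitely many orbits. Put $\cE=\bigoplus_{\tau,\gamma}\Ext^\bullet_\Gamma(\cL_\tau,\cL_\gamma)$, and let $e_\tau\in\cE$ be the identity of $\cL_\tau$. The filtration by orbits shows that $\cE$ is a finite $H^*_\Gamma$-module, so it is noetherian. Let $\dgPer(\cE)$ be the perfect derived category of right dg-modules over $\cE$, with zero differential on $\cE$. The following is Deligne's principle that purity implies formality (compare \cite{V1}, \cite{Sch}, \cite{SVW}).

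\begin{prop}\label{formal}
Suppose each $\Ext^\bullet_\Gamma(\cL_\tau,\cL_\gamma)$ is pure of weight $d_\gamma-d_\tau$. Then there is a triangulated equivalence $D_\Gamma(X)\simeq\dgPer(\cE)$ taking $\cL_\tau$ to $e_\tau\cE$.
\end{prop}
\begin{proof}
By \cite{T}, mixed Hodge modules on stacks form symmetric monoidal stable $\infty$-categories with the six operations, compatibly with passage to underlying sheaves. Taking global sections of internal Hom, the complexes $R\Hom(\cL_\tau,\cL_\gamma)$ and their compositions lift to the derived $\infty$-category of ind-mixed Hodge structures. The forgetful functor on rational mixed Hodge structures lifts to an exact tensor functor to graded vector spaces that splits the weight filtration \cite[\S\S3--4]{CH}. So the dg-algebra $\bigoplus_{\tau,\gamma} R\Hom(\cL_\tau,\cL_\gamma)$ has a model $E=\bigoplus E^{k,n}$ with an additional grading $n$ by weight, preserved by the differential.

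Subtract $d_\gamma-d_\tau$ from the weights on the $(\tau,\gamma)$ component. This respects composition, and the cohomology now lies on the diagonal $k=n$. The subalgebra
\[ \bigoplus_{k<n}E^{k,n}\oplus\bigoplus_k\ker(d|_{E^{k,k}}) \]
maps quasi-isomorphically to both $E$ and $\cE$. As the $\cL_\tau$ generate the idempotent complete category $D_\Gamma(X)$, we obtain $D_\Gamma(X)\simeq\dgPer(E)\simeq\dgPer(\cE)$.
\end{proof}

\begin{cor}\label{formalcases}
There is such an equivalence for $D_P(X)$ in the situation of Theorem \ref{main}, and for $D_G(X)$ in the situation of Theorem \ref{cone}.
\end{cor}

For a connected group $L$ acting on a point, Proposition \ref{formal} is the equivalence $D_L(\mathrm{pt})\simeq\dgPer(H^*_L)$ of \cite[12.7.2]{BL}. We next record an obstruction to the existence of any equivalence. It combines the ghost argument (see \cite{R}) with a trace argument of Lenzing \cite{Le}.

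\begin{prop}\label{obstruction}
Suppose $D_\Gamma(X)$ and $\dgPer(\cE)$ are equivalent as triangulated categories. Then every homogeneous nilpotent element of $\cE$ is a sum of commutators $ab-ba$.
\end{prop}
\begin{proof}
For an object $T$, let $\langle T\rangle_n$ consist of the summands of iterated extensions of $n$ finite direct sums of shifts of $T$. Call a triangulated category \emph{strongly generated} if it equals some $\langle T\rangle_n$.

For $L$ connected, $H^*_L$ is a polynomial ring. So $D_L(\mathrm{pt})$ is strongly generated, by Hilbert's syzygy theorem. Each object of $D_\Gamma(\Gamma/\Gamma_x)$ is a summand of the direct image of its pullback to $\Gamma/\Gamma_x^0$, so this category is strongly generated too. Filtering by orbits, the same holds for $D_\Gamma(X)$. The hypothesis therefore gives $\dgPer(\cE)=\langle\cE\rangle_n$ for some $n\geq1$.

Let $M$ be a finitely generated graded $\cE$-module. Choose a resolution $F_\bullet$ by finitely generated graded free modules, with syzygies $M_0=M,M_1,M_2,\dots$. Let $T$ be the total dg-module of $F_n\to\dots\to F_0$. The connecting morphisms $M_i\to M_{i+1}[1]$ vanish on cohomology. By induction on $n$, a composite of $n$ such morphisms kills every morphism from an object of $\langle\cE\rangle_n$. So $T\to M\to M_n[n]$ is zero. Up to sign, this composite is represented by the surjection $F_n\to M_n$. As $T$ is homotopically projective, there is a null-homotopy, that is, $F_n\to M_n$ factors through $F_n\to F_{n-1}$. Hence $M_n\subseteq F_{n-1}$ splits, and $M$ has finite projective dimension.

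Consequently, the Hattori-Stallings trace with values in $\cE/[\cE,\cE]$ is defined for endomorphisms of such modules, and it is additive in short exact sequences. Let $c$ be homogeneous and nilpotent. Left multiplication by $c$ on $\cE$ has trace $c$. But it induces zero on the layers of the finite filtration by the $c^i\cE$. So $c\in[\cE,\cE]$.
\end{proof}

\subsection{A counterexample}\label{s:counter}
Let $SL_2\times SL_2$ act on $F=(\PP^1)^3\times(\PP^1)^3$, each factor moving one triple of points. Write $z=(p,q)$ for a point of $F$. The determinants $p_{ij}=\det(p_i,p_j)$ and $q_{ij}=\det(q_i,q_j)$ give invariant sections
\begin{align*}
m_1&=p_{13}\,p_{23}\,q_{13}\,q_{23}&&\mbox{of}\quad\cN_1=\cO(1,1,2;1,1,2),\\
m_2&=p_{12}^3\,q_{12}^3&&\mbox{of}\quad\cN_2=\cO(3,3,0;3,3,0).
\end{align*}
The open orbit is $F_0=\{m_1m_2\neq0\}$. We have $\cN_2\otimes\cN_1^{-1}=\cN^2$, where $\cN=\cO(1,1,-1;1,1,-1)$. The central elements $\sigma_1=(-1,1)$ and $\sigma_2=(1,-1)$ act trivially on $\cN_1$ and $\cN_2$, and by $-1$ on $\cN$.

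Let $Y\to F$ be the $\PP^1\times\PP^1$-bundle of triples $(z,v_1,v_2)$ with $v_i\in(\cN_i)_z\cup\{\infty\}$. Let $\Aff\subseteq PGL_2$ be the Borel subgroup of maps $\zeta\mapsto a\zeta+b$. It acts on $Y$ by
\[ v_i\mapsto av_i+b\,m_i(z), \]
commuting with $SL_2\times SL_2$. Let $\Delta\subseteq Y$ be the locus over $F_0$ where $v_1/m_1=v_2/m_2\neq\infty$, and let $H$ be its closure. Put
\begin{align*}
\Gamma&=SL_2\times SL_2\times\Aff,& G&=SL_2\times SL_2\times PGL_2,\\
X&=G\qtimes{\Gamma}Y,& X'&=G\qtimes{\Gamma}H.
\end{align*}
Then $X$ is smooth and projective of dimension $9$. The divisor $X'$ has open orbit $PGL_2\times PGL_2\times PGL_2/\CC^*$, so its complexity is $2$.

\begin{thm}\label{counter}
The group $G$ has finitely many orbits on $X$. There is a simple equivariant perverse sheaf $\cL$, with support $X'$, such that $\Ext^3_G(\cL,\cL)$ is one dimensional, and so is not pure of weight $3$. There is no equivalence of triangulated categories between $D_G(X)$ and $\dgPer(\cE)$. The same holds for $X'$ and its own extension algebra.
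\end{thm}

The proof occupies the rest of this section. By the induction equivalence, we may work with $\Gamma$ acting on $Y$. Let $Y_0$ be the preimage of $F_0$, and set
\[ \Omega=\{m_1=m_2=0,\ v_1,v_2\notin\{0,\infty\}\},\qquad\overline\Gamma=\Gamma/\langle\sigma_1,\sigma_2\rangle. \]

\begin{lemma}\label{orbits}
The group $\Gamma$ has finitely many orbits on $Y$. Those in $\Omega$ are the preimages of the orbits in $\{m_1=m_2=0\}\subseteq F$. If $y\in Y_0\cup\Omega$, then $\overline\Gamma_y$ is connected. Otherwise, $\Gamma_y^0$ contains $\sigma_1$ or $\sigma_2$.
\end{lemma}
\begin{proof}
There are $25$ orbits in $F$. Consider the action of $\Aff$ on a fibre $Y_z$. If $z\in F_0$, it is the diagonal action on $\PP^1\times\PP^1$ in the coordinates $v_i/m_i$, with five orbits. If exactly one $m_i(z)$ vanishes, there are six orbits. If both vanish, there are eight orbits outside $\Omega$. In each case the isotropy groups in $\Aff$ are cut out by affine linear equations in $(a,b)$, so they are connected. As $PGL_2\times PGL_2$ acts freely on $F_0$, this settles the points of $Y_0$.

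The stabilizer in $PGL_2$ of a triple $p$ with a repeated point is a torus $\CC^*$ or a Borel subgroup. Its maximal torus acts on the fibre of $\cO(2,2,-2)$ with weight $\pm3$ if $p_1=p_2\neq p_3$, and with weight $\pm1$ in the three other cases. So if $m_1(z)=m_2(z)=0$, the stabilizer of $z$ in $PGL_2\times PGL_2$ acts on $\cN_z^2$ by a non-trivial character $\chi$ with connected kernel. The $\Aff$-orbits in $\Omega\cap Y_z$ are the fibres of $v_2/v_1\in\cN_z^2-\{0\}$. Hence $\Omega\cap Y_z$ lies in one $\Gamma$-orbit, and its isotropy groups in $\overline\Gamma$ are extensions of $\ker\chi$ by the additive group.

Finally, let $y\notin Y_0\cup\Omega$ lie over $z$. As $z\notin F_0$, it is fixed by a torus $T\subseteq SL_2\times SL_2$ containing some $\sigma_i$. Being connected, $T$ preserves each of the finitely many $\Aff$-orbits in $Y_z-\Omega$. So $(T\times\Aff)_y$ maps onto $T$ with connected kernel. It is therefore connected, and it contains $\sigma_i$.
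\end{proof}

The $\sigma_i$ are central and act trivially on $Y$. So they act on each object of $D_\Gamma(Y)$, and split this category into four direct factors. Call an object \emph{genuine} if both act by $-1$. By Lemma \ref{orbits}, the stalks and costalks of a genuine object vanish outside $Y_0\cup\Omega$.

Let $t$ be the invariant nowhere vanishing section of $\cN^2$ given by $m_2/m_1$ on $Y_0$, and by $v_2/v_1$ on $\Omega$. On each of these sets, the square roots of $t$ in $\cN$ form an equivariant double cover. Its sign local system $\varepsilon$ is genuine. By Lemma \ref{orbits}, $\varepsilon$ is the only irreducible genuine local system on an orbit $w\subseteq Y_0\cup\Omega$. So the simple genuine perverse sheaves are the $\cL_w=\IC(\overline w,\varepsilon)$ for these $w$. Put $d_w=\dim(w)$ and $\cL=\cL_\Delta$. Let $O\subseteq\Omega$ be the orbit where $p_1=p_2=p_3$ and $q_1=q_2=q_3$. Then $d_\Delta=7$ and $d_O=4$.

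\begin{lemma}\label{away}
If $w\neq\Delta$, then $\cL_w$ is pointwise pure and pointwise Tate. The same holds for $\cL$ at all points outside $O$.
\end{lemma}
\begin{proof}
By self-duality it suffices to consider stalks. If $w\subseteq\Omega$, then $\overline w\cap\Omega$ is smooth, since orbit closures in $F$ are smooth. So $\cL_w$ is $\varepsilon[d_w]$ on this set, and zero elsewhere. If $w\subseteq Y_0$ and $w\neq\Delta$, then $\overline w$ is smooth over $F$. So $\cL_w$ is a shifted pullback of $\IC(F,\varepsilon)$, which vanishes outside $F_0$ because it is genuine.

The variety $H\cap Y_0$ is smooth. Consider the open set where $v_1,v_2\notin\{0,\infty\}$. In it, $\Omega$ has codimension $2$, so $H$ coincides with the hypersurface
\[ t\,m_1=m_2,\qquad t=v_2/v_1, \]
and contains $\Omega$. The two definitions of $t$ agree on this hypersurface. So $\varepsilon$ is a local system on it, and there $\cL=\IC(H)\otimes\varepsilon$.

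Take a point of $\Omega-O$. By symmetry, assume that the $q_i$ are not all equal. At most one $q_{ij}$ vanishes, and if one does it is a local coordinate $\eta$. If the $p_i$ are not all equal either, then $m_1$ vanishes to order one and $m_2$ to order three, so $H$ is smooth. Otherwise use local coordinates with $p_{13}=x_1$, $p_{23}=x_2$, $p_{12}=x_1-x_2$. After absorbing units, the equation of $H$ is
\[ x_1x_2=g\cdot(x_1-x_2)^3\qquad\mbox{or}\qquad\eta\,x_1x_2=(x_1-x_2)^3, \]
where $g$ is a function of the remaining coordinates. In the first case, the Morse lemma with parameters shows that $H$ consists of two smooth branches. In the second, $H$ is the product of a smooth variety and the cone over a nodal cubic. The normalization of that cone is $\CC^2/\mu_3$. So, over these points, the normalization $\nu$ of $H$ has only quotient singularities, and $\IC(H)=\nu_*\QQ[7]$.
\end{proof}

To study $\cL$ along $O$, choose an affine coordinate on $\PP^1$ and trivialize the line bundles so that $p_{ij}=p_i-p_j$ and $q_{ij}=q_i-q_j$. The four dimensional affine space
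\[ p=(x_1,x_2,0),\qquad q=(y_1,y_2,0),\qquad v_1=v_2=1 \]
is transverse to $O$ at its origin. It meets $H$ in the threefold
\[ Z=\{x_1x_2y_1y_2=(x_1-x_2)^3(y_1-y_2)^3\}. \]
The isotropy group of the origin in $\overline\Gamma$ is the semidirect product of a unipotent group and a torus $T=\CC^*$, acting on $(x_1,x_2,y_1,y_2)$ with weights $(1,1,-1,-1)$. Put
\[ R=H^*_T=\QQ[u],\qquad\overline R=R/(u). \]
Tensoring with $\varepsilon$ identifies the genuine part of $D_\Gamma(O)$ with $D_T(\mathrm{pt})=\dgPer(R)$. By transversality, $\cL[-7]|_O$ corresponds to the stalk $\cI_0$ of $\cI=\IC(Z)[-3]$. The complex $\cI$ is pure of weight $0$, and $H^k(\cI_0)=0$ unless $0\leq k\leq2$.

\begin{lemma}\label{hone}
$H^1(\cI_0)$ is one dimensional, of weight $0$.
\end{lemma}
\begin{proof}
Blow up the origin in the $x$-plane and in the $y$-plane. Write $x=r\hat x$ and $y=r'\hat y$, with $[\hat x],[\hat y]\in\PP^1$. The strict transform $Z_1$ of $Z$ has equation
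\[ \hat x_1\hat x_2\hat y_1\hat y_2=rr'(\hat x_1-\hat x_2)^3(\hat y_1-\hat y_2)^3. \]
Its fibre over $0$ is the cycle of four lines $\Sigma=\{\hat x_1\hat x_2\hat y_1\hat y_2=0\}\subseteq\PP^1\times\PP^1$. Along $\Sigma$, the threefold $Z_1$ is smooth except for ordinary double points at the four corners. Choose a resolution $\rho\colon Z_2\to Z_1\to Z$ which, near $\Sigma$, is the blow-up of these points. The fibres of $\rho^{-1}(0)\to\Sigma$ are points and smooth quadric surfaces. So $H^1(\rho^{-1}(0))=H^1(\Sigma)$, which is one dimensional of weight $0$.

By the decomposition theorem, $\rho_*\QQ=\cI\oplus\cF$, with $\cF$ supported on a nowhere dense closed subvariety. Removing a nowhere dense closed analytic subset from a complex manifold induces an injection on $H^1$. Applied to the preimages of neighbourhoods of $0$, this gives $H^1(\cF_0)=0$. Hence $H^1(\cI_0)=H^1(\rho^{-1}(0))$.
\end{proof}

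\begin{lemma}\label{torsion}
In $\dgPer(R)$, the object $\cI_0$ is the direct sum of $\overline R[-1]$ and even shifts of $R$.
\end{lemma}
\begin{proof}
The differential $H^1(\cI_0)\to H^2_T\otimes H^0(\cI_0)$ goes from weight $0$ to weight $2$, so it vanishes. Hence there is a non-zero class $\alpha\in H^1_T(\cI_0)$ of weight $0$. The Euler class $u^4$ vanishes in $H^*_T(\CC^4-\{0\})$. So, if $j$ is the inclusion of $Z-\{0\}$, then $u^4\alpha$ maps to zero in $H^9_T((j_*j^*\cI)_0)$. It therefore comes from the ninth equivariant cohomology group of the costalk of $\cI$ at $0$. All weights in that group are at least $9$, while $u^4\alpha$ has weight $8$. So $u^4\alpha=0$.

As $R$ has global dimension one, each object of $\dgPer(R)$ is a direct sum of modules $R[-k]$ and $(R/u^n)[-k]$. Their non-equivariant cohomology is one dimensional in degree $k$, resp.\ in each of the degrees $k$ and $k+2n-1$. For $\cI_0$ these degrees lie between $0$ and $2$. So the only possible torsion summands are $\overline R$ and $\overline R[-1]$. The class $\alpha$ shows that $\overline R[-1]$ occurs. By Lemma \ref{hone}, no other summand contributes to degree $1$. So the others are copies of $R$ and $R[-2]$.
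\end{proof}

Call an element of $\Ext^k_\Gamma(\cL_v,\cL_w)$ \emph{odd} if $k+d_v+d_w$ is odd. This parity is additive under composition.

\begin{prop}\label{oddclass}
Up to scalars, there is exactly one non-zero odd extension $c$ between simple genuine perverse sheaves. It lies in $\Ext^3_\Gamma(\cL,\cL)$.
\end{prop}
\begin{proof}
Put $\cA_w=\cL_w[-d_w]$, which is pure of weight $0$. We must find the extensions of odd degree between the $\cA_w$. Let $i$ be the inclusion of $O$, and $U=Y-\overline O$. Genuine objects have no stalks or costalks on $\overline O-O$. So there is a long exact sequence
\[ \cdots\to\Ext^k_\Gamma(i^*\cA_v,i^!\cA_w)\to\Ext^k_\Gamma(\cA_v,\cA_w)\to\Ext^k_\Gamma(\cA_v|_U,\cA_w|_U)\to\cdots. \]
By Lemmas \ref{away} and \ref{devissage}, the right term is Tate and pure of weight $k$. In particular it vanishes for odd $k$. All weights in $\Ext^{k+1}_\Gamma(i^*\cA_v,i^!\cA_w)$ are at least $k+1$. So the connecting maps vanish, and for odd $k$ the first arrow is bijective.

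For $w\neq\Delta$, both $i^*\cA_w$ and $i^!\cA_w$ are sums of even shifts of $R$, by Lemma \ref{away}. The object $i^*\cA_\Delta$ is described by Lemma \ref{torsion}. As $O$ has codimension $3$ in $H$, Verdier duality gives $i^!\cA_\Delta\simeq R\Hom_R(i^*\cA_\Delta,R)[-6]$. Now $R\Hom_R(\overline R,R)=\overline R[1]$. So $i^!\cA_\Delta$ is the direct sum of $\overline R[-4]$ and even shifts of $R$.

The extensions from $R$ to $R$, from $R$ to $\overline R[-4]$, and from $\overline R[-1]$ to $R$ all have even degree. Those from $\overline R[-1]$ to $\overline R[-4]$ form a two dimensional space, with one class of degree $2$ and one of degree $3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Finiteness of the number of orbits is Lemma \ref{orbits}. By Proposition \ref{oddclass}, $\Ext^3_\Gamma(\cL,\cL)=\QQ c$. A pure Hodge structure of odd weight has even dimension, so this group is not pure of weight $3$.

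The element $c^3$ is odd of degree $9$, so $c^3=0$. Let $\lambda\colon\cE\to\QQ c$ be the projection onto the summand $\Ext^3_\Gamma(\cL,\cL)$. Suppose $a,b$ are homogeneous extensions between simple objects, with $\lambda(ab)\neq0$. Then these objects are all genuine, and one of $a,b$ is odd. That one is a multiple of $c$, and the other is a scalar endomorphism of $\cL$. So $ab=ba$. It follows that $\lambda$ vanishes on $[\cE,\cE]$, and hence that $c\notin[\cE,\cE]$. By Proposition \ref{obstruction}, $D_G(X)$ is not equivalent to $\dgPer(\cE)$.

The extension algebra of $X'$ is the sum of the components of $\cE$ between simple objects supported on $X'$. It contains $c$, and the same argument applies.
\end{proof}

\begin{thebibliography}{SVW}
\bibitem[ABV]{ABV} J. Adams, D. Barbasch, D. Vogan, \emph{The Langlands classification and irreducible characters for real reductive groups}, Progr. Math. 104, Birkh\"auser, 1992.
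\bibitem[BL]{BL} J. Bernstein, V. Lunts, \emph{Equivariant sheaves and functors}, Lecture Notes in Math. 1578, Springer, 1994.
\bibitem[Br]{Br} M. Brion, \emph{On orbit closures of spherical subgroups in flag varieties}, Comment. Math. Helv. 76 (2001).
\bibitem[BJ]{BJ} M. Brion, R. Joshua, \emph{Vanishing of odd dimensional intersection cohomology II}, Math. Ann. 321 (2001).
\bibitem[CH]{CH} J. Cirici, G. Horel, \emph{Mixed Hodge structures and formality of symmetric monoidal functors}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem[D]{D} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).
\bibitem[Gu]{Gu} S. Guillermou, \emph{Equivariant derived category of a complete symmetric variety}, Represent. Theory 9 (2005).
\bibitem[J]{J} R. Joshua, \emph{Equivariant derived categories for toroidal group imbeddings}, Transform. Groups 27 (2022).
\bibitem[KN]{KN} G. Kempf, L. Ness, \emph{The length of vectors in representation spaces}, in Lecture Notes in Math. 732, Springer, 1979.
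\bibitem[Ki]{Ki} T. Kinjo, \emph{Decomposition theorem for good moduli morphisms}, preprint, 2024.
\bibitem[Le]{Le} H. Lenzing, \emph{Nilpotente Elemente in Ringen von endlicher globaler Dimension}, Math. Z. 108 (1969).
\bibitem[Lu]{Lu} D. Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France 33 (1973).
\bibitem[Lun]{Lun} V. Lunts, \emph{Equivariant sheaves on toric varieties}, Compositio Math. 96 (1995).
\bibitem[LV]{LV} G. Lusztig, D. Vogan, \emph{Singularities of closures of $K$-orbits on flag manifolds}, Invent. Math. 71 (1983).
\bibitem[MS]{MS} J. G. M. Mars, T. A. Springer, \emph{Hecke algebra representations related to spherical varieties}, Represent. Theory 2 (1998).
\bibitem[N]{N} A. Neeman, \emph{The topology of quotient varieties}, Ann. of Math. 122 (1985).
\bibitem[RS]{RS} R. W. Richardson, T. A. Springer, \emph{The Bruhat order on symmetric varieties}, Geom. Dedicata 35 (1990).
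\bibitem[R]{R} R. Rouquier, \emph{Dimensions of triangulated categories}, J. K-Theory 1 (2008).
\bibitem[Sa]{Sa} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).
\bibitem[Sch]{Sch} O. Schn\"urer, \emph{Equivariant sheaves on flag varieties}, Math. Z. 267 (2011).
\bibitem[So]{So} W. Soergel, \emph{Langlands' philosophy and Koszul duality}, in Algebra -- representation theory (Constanta, 2000), Kluwer, 2001.
\bibitem[SVW]{SVW} W. Soergel, R. Virk, M. Wendt, \emph{Equivariant motives and geometric representation theory}, arXiv:1809.05480.
\bibitem[Sp]{Sp} T. A. Springer, \emph{Intersection cohomology of $B\times B$-orbit closures in group compactifications}, J. Algebra 258 (2002).
\bibitem[Su]{Su} H. Sumihiro, \emph{Equivariant completion}, J. Math. Kyoto Univ. 14 (1974).
\bibitem[T]{T} S. Tubach, \emph{Mixed Hodge modules on stacks}, arXiv:2407.02256.
\bibitem[Vi]{Vi} E. B. Vinberg, \emph{Complexity of actions of reductive groups}, Funct. Anal. Appl. 20 (1986).
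\bibitem[V1]{V1} R. Virk, \emph{Some geometric facets of the Langlands correspondence for real groups}, arXiv:1312.7483.
\bibitem[V2]{V2} R. Virk, \emph{Tate classes, equivariant geometry and purity}, arXiv:1507.07279.
\end{thebibliography}
\end{document}
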